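# ON THE LOCUS WHERE MONODROMY DROPS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a connected nonsingular quasi-projective complex variety, of dimension $n$ and with fundamental group $\Gamma$. Let $\rho$ be a representation of $\Gamma$ with Zariski dense image in a semisimple group $G$. An irreducible subvariety $Z$ of $X$ determines, up to conjugacy, a subgroup $\Gamma_Z$ of $\Gamma$: the image of the fundamental group of its smooth locus. For a general linear section of positive dimension, $\Gamma_Z=\Gamma$. For particular $Z$, the group $\rho(\Gamma_Z)$ may fail to be dense. The solutions of the differential equation with monodromy $\rho$ then satisfy new algebraic relations along $Z$. One would like to know where such $Z$ lie, and how they depend on $\rho$.

A classical instance is that of two hypergeometric equations, placed on the two factors of $(\mathbb P^1-\{0,1,\infty\})^2$. The curves in question are the algebraic transformations of one equation into the other. Those of Kummer and Goursat hold for whole families of exponents [31]. The equations of the arithmetic triangle groups, which are finite in number [30], have infinitely many transformations, the Hecke correspondences.

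We prove that this pattern is general. For given $X$ and $G$, one proper closed subset of $X$ accounts for all representations at once, with finitely many exceptions. The exceptions come from integral variations of Hodge structure.

For one fixed integral variation, the distribution of these subvarieties was studied by Klingler and Otwinowska [23], by Baldi, Klingler and Ullmo [5], and, in the mixed case, by Baldi and Urbanik [8]. For ball quotients see [3] and [7]. Baldi and Lam [6] have shown that much of the theory fails for rational variations without a lattice. Here $\rho$ ranges over the whole character variety, and nothing is assumed about its traces or its monodromy at infinity. Our argument does not compute the closed subset or the exceptions.

Let $G=G_1\times\dots\times G_m$ be a product of simple complex groups of adjoint type, with Lie algebra $\mathfrak g=\bigoplus\mathfrak g_i$. We call $\rho:\Gamma\to G$ *dense* if its image is Zariski dense. Its projections are written $\rho_i$, and the local systems $\mathrm{Ad}\,\rho_i$ are its *factors*.

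A smooth connected locally closed $Y\subset X$ of positive dimension is *mobile* if it is a fiber of a family $\mathcal Y\subset X\times B$, where $B$ is smooth and connected, $\mathcal Y\to B$ is smooth and topologically locally trivial, and $\mathcal Y\to X$ is dominant. We call $\rho_i$ *big* if $\rho_i(\Gamma_Y)\ne1$ for every mobile $Y$. This holds if $\rho_i$ is generically large in Kollár's sense.

An irreducible subvariety $Z$ of positive dimension is *special* for the dense representation $\rho$ if $\rho(\Gamma_Z)$ is not dense and

**(∗)** for each $i$, either $\rho_i(\Gamma_Z)$ is infinite or $\rho_i$ is big.

Condition (∗) discards the fibers of maps along which some $\rho_i$ is a pull back.

**Theorem 1.1.** *Given $X$ and $G$, there are a proper Zariski closed subset $X_1\subset X$ and a finite set $\Lambda$ of local systems with the following property. If a dense $\rho:\Gamma\to G$ has a special subvariety not contained in $X_1$, then one of its factors belongs to $\Lambda$. Each member of $\Lambda$ is a direct factor of a polarized integral variation of Hodge structure.*

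The diagonal of a product $C\times C$ shows that $X_1$ is needed, and Hecke correspondences show that $\Lambda$ is.

**Corollary 1.2.** *Let $G$ be simple and $\rho$ dense, with $\mathrm{Ad}\,\rho\notin\Lambda$. On every irreducible subvariety of positive dimension not contained in $X_1$, the monodromy of $\rho$ is finite or dense. If $\rho$ is big, it is dense.*

**Proof:** This is the case $m=1$.

**Corollary 1.3.** *Let $C$, $C'$ be smooth connected curves and let $G$ be simple. There is a finite set of curves in $C\times C'$ with the following property. Let $\rho$, $\rho'$ be dense representations in $G$ of $\pi_1(C)$, $\pi_1(C')$, neither conjugate to a member of a certain finite list. If they become conjugate on the normalization of an irreducible correspondence $Z\subset C\times C'$ dominating both curves, then $Z$ belongs to that set.*

**Proof:** The pair $(\rho,\rho')$ is dense in $G\times G$, and $Z$ is special for it. A dense representation is determined by its adjoint local system up to $\mathrm{Aut}(G)$, hence up to finitely many conjugacy classes.

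**Corollary 1.4.** *Let $G$ be simple. There are a proper closed $X_1\subset X$ and a finite set $\Lambda$ as in 1.1 with the following property. Let $\mathcal V$ be a polarized rational variation of Hodge structure on $X$, of any rank. Assume its algebraic monodromy group is connected and $\mathbb Q$-simple, with complex factors isogenous to $G$. If its Hodge locus contains an irreducible algebraic subvariety $Y\not\subset X_1$ on which the period map is not constant, then its adjoint monodromy has a factor in $\Lambda$.*

**Proof:** In each tensor space, the Hodge tensors at a very general point of $Y$ form a subspace stable under $\Gamma_Y$. If the monodromy of $Y$ were dense, this subspace would be stable under $\Gamma$. The theorem of the fixed part, applied to the orthogonal projector onto it, would make it Hodge everywhere. So the monodromy group of $Y$ is a proper subgroup.

This subgroup is infinite and defined over $\mathbb Q$, hence has infinite image in each simple factor. By the lemma of Goursat and Ribet, its image in one factor, or in a product of two, is not dense. Apply 1.1 to $G$ and to $G\times G$.

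&nbsp;

We shall deduce 1.1 from a statement about flat sections. A *curve* will be a smooth connected locally closed curve in $X$. Fix a representation $V\neq0$ of $G$ such that $V^{G_i}=0$ for all $i$. Call $\rho$ *good for the curve* $Z$ if it is dense, satisfies (∗), and $\rho(\Gamma_Z)$ fixes a non zero vector of $V$.

**Theorem 1.5.** *There is a proper closed $X_1\subset X$ such that the representations which are good for some curve $Z\not\subset X_1$ form finitely many conjugacy classes. Their factors are direct factors of polarized integral variations of Hodge structure.*

**Proof of 1.5 ⇒ 1.1:** By the Lefschetz theorem, a subvariety not contained in $X_1$ contains a curve, not contained in $X_1$, with the same image in $\Gamma$. So let $Z$ be a special curve. The Zariski closure $H$ of $\rho(\Gamma_Z)$ is reductive, because pull back preserves semisimplicity [26, 25.30].

The proper reductive subgroups of $G_i$ are contained in conjugates of finitely many of them. Indeed, such a subgroup normalizes a non trivial connected semisimple subgroup, or normalizes a proper connected reductive subgroup of maximal rank, or is finite of bounded order (Jordan's theorem). In each case there are finitely many classes. If $H'\ne G_i$ is reductive, $G_i/H'$ is affine of positive dimension, so $H'$ fixes a vector in some non trivial irreducible representation. Hence there is one representation $V_i$ of $G_i$, without invariants, in which every proper reductive subgroup fixes a non zero vector.

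If $H$ does not map onto $G_i$, apply 1.5 to $(G_i,V_i)$. If $H$ maps onto every $G_i$, its image in some $G_i\times G_j$ is the graph of an isomorphism, and we apply 1.5 to $(G_i\times G_j,\ \mathfrak g_i\otimes\mathfrak g_j)$.

&nbsp;

In §2 we reduce 1.5 to a statement of Hodge theory, Theorem 2.4. That statement is proved in §4, with the tools collected in §3.

## 2. Notations. Plan of the proof.

**2.1.** We keep $G$ and $V$ as in 1.5, give them their split $\mathbb Q$-structures, and put $r=\dim G$. The representation $V$ is faithful. For a representation $W$ of $G$, we write $W_\rho$ for the associated local system. The terms dense, big and good make sense over any extension field of $\mathbb C$.

Density is a Zariski open condition on $\mathrm{Hom}(\Gamma,G)$ [1, 8.2]. A dominant morphism of smooth connected varieties has image of finite index on fundamental groups, and an open immersion is surjective on them. If $Z\subset\bar Y$, a subgroup of finite index of $\Gamma_Z$ is conjugate into $\Gamma_Y$, as one sees on the normalization of $\bar Y$.

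**Lemma 2.2.** *Let $Y$ be mobile and $Z\subset\bar Y$. Then $\Gamma_Y$ is normalized by a subgroup of finite index of $\Gamma$. If $\rho$ is dense and satisfies* (∗), *then $\rho(\Gamma_Y)$ is dense.*

**Proof:** The image of $\pi_1(Y)$ is normal in $\pi_1(\mathcal Y)$, and the image of $\pi_1(\mathcal Y)$ has finite index in $\Gamma$. So the closure of $\rho(\Gamma_Y)$ is normal in $G$. By (∗), its image in each $G_i$ is non trivial.

**2.3.** We call $\rho$ *quasi-unipotent* if $\mathrm{Ad}\,\rho$ has quasi-unipotent local monodromy at infinity. We call it *Hodge* if, in addition, $\mathrm{Ad}\,\rho$ underlies a polarized complex variation of Hodge structure.

If $\rho$ is Hodge, the sum of $\mathrm{Ad}\,\rho$ and its complex conjugate underlies a polarized real variation of weight $0$. Now $V$ is a direct factor of a fixed sum of tensor powers of $\mathfrak g$. The same construction applied to this real variation gives a polarized real variation $\mathcal V(\rho)$ of weight $0$. Its rank depends only on $G$ and $V$, and its complexification has $V_\rho$ as a direct factor.

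**Theorem 2.4.** *There is a proper closed $X_1\subset X$ such that every curve $Z\not\subset X_1$ has the following properties.*

*(i) Let $\rho:\Gamma\to G(\mathbb C[[t]])$ be good for $Z$ over $\mathbb C((t))$, and let its reduction $\rho_0$ modulo $t$ be Hodge. Then the traces of $\mathrm{Ad}\,\rho$ are constant.*

*(ii) The Hodge representations which are good for $Z$ have, all together, at most $mn$ non isomorphic factors which are not unitary.*

In (i), $\rho_0$ is not assumed dense. Until 2.10 we admit 2.4 and fix a curve $Z\not\subset X_1$.

**2.5.** Let $\Sigma\subset\mathrm{Hom}(\Gamma,G)$ be the closed subvariety where $\Gamma_Z$ fixes a non zero vector of $V$. It is defined over $\mathbb Q$ and stable under conjugation. A dense point of $\Sigma$ fails to be good exactly when it lies in one of the closed sets
$$\{\rho:\ |\rho_i(\Gamma_Z)|\le N,\quad \rho_i(\Gamma_Y)=1\},\qquad Y\text{ mobile}.\tag{2.5.1}$$
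These are defined over $\mathbb Q$, and there are countably many of them.

Thus an irreducible component of $\Sigma$ which has dense points but no good point is contained in one set (2.5.1). Choose such a set for each such component. Let $\Sigma^\circ$ be the set of dense points of $\Sigma$ lying in none of the chosen sets. It is open in $\Sigma$, is defined over $\mathbb Q$, and contains every good point. Every component of $\Sigma$ which meets it has good points.

Replace each chosen $Y$ by a curve with the same image in $\Gamma$. We obtain curves $Z_0=Z,Z_1,\dots,Z_s$, and:

**(2.5.2)** *Whether a dense $\rho$ belongs to $\Sigma^\circ$ depends only on the numbers $\dim H^0(Z_a,W_\rho)$, for $0\le a\le s$ and $W$ a representation of $G$.*

Indeed, the closure $H$ of $\rho_i(\Gamma_{Z_a})$ is reductive, and it does not contain $-1\in GL(\mathfrak g_i)$. Integration over a maximal compact subgroup shows that $\dim(\mathfrak g_i^{\otimes2e})^H/(\dim\mathfrak g_i)^{2e}$ tends to $1/|H|$ as $e\to\infty$, the limit being $0$ if $H$ is infinite.

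The next lemma adapts an argument of Esnault and Kerz [15].

**Lemma 2.6.** *Quasi-unipotent points are Zariski dense in $\Sigma$.*

**Proof:** Let $\gamma_1,\dots,\gamma_b$ be loops around the components of the boundary of a normal crossing compactification of $X$. Let $T$ be a component of $\Sigma$. Let $\epsilon:T\to(\mathbb G_m^r/S_r)^b$ give the eigenvalues of the $\mathrm{Ad}\,\rho(\gamma_j)$, and let $A\subset\mathbb G_m^{rb}$ be the inverse image of the closure of $\epsilon(T)$. It suffices to show that torsion points are dense in $A$.

Choose a smooth point $\rho^*\in T(\bar{\mathbb Q})$ lying on no other component. For a suitable prime $\ell$, it has values in $G(\mathcal O)$, with $\mathcal O$ a ring of $\ell$-adic integers. For $e$ large, the set $U$ of points of $\Sigma(\mathcal O)$ congruent to $\rho^*$ modulo $\ell^e$ is contained in $T$, and is Zariski dense in it. Its members extend to the profinite completion $\hat\Gamma$.

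Define $X$, its boundary components, $Z$ and a base point on $Z$ over a finitely generated field. The Galois group of this field acts on $\hat\Gamma$ and preserves the closure of $\Gamma_Z$. An element $\sigma$ takes $\gamma_j$ to a conjugate of $\gamma_j^{\chi(\sigma)}$, where $\chi$ is the cyclotomic character. An open subgroup preserves $U$, and has open image under $\chi$.

The reductions of the eigenvalues occurring on $U$ have order dividing a fixed integer $d$ prime to $\ell$. Choose $\sigma$ preserving $U$ such that $\chi(\sigma)$ agrees, in $\mathbb Z_\ell\times\mathbb Z/d$, with an integer $q>1$. Then $\epsilon(\rho\sigma)=\epsilon(\rho)^q$ on $U$, so $A$ is stable under the $q$-th power map.

The components of $A$ are permuted transitively by $S_r^b$, so have the same dimension. One of them is therefore mapped onto itself by an iterate of the $q$-th power map. It is a torsion translate of a subtorus [20, Lemme 10], and so are the others.

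**2.7.** Let $\mathcal M$ be the variety of semisimple local systems of rank $r$ on $X$, and put $\pi(\rho)=[\mathrm{Ad}\,\rho]\in\mathcal M$. The induced morphism $\mathrm{Hom}(\Gamma,G)/\!/G\to\mathcal M$ is finite [32]. Hence $\pi$ takes closed invariant subsets to closed subsets.

We use non abelian Hodge theory in the following form ([28] for projective $X$; [25, Ch. 10] and [4] in general). Multiplying the Higgs field by $\tau>0$ defines a tensor autoequivalence $L\mapsto L^\tau$ of the category of semisimple local systems with quasi-unipotent monodromy at infinity. It commutes with pull back and preserves the eigenvalues at infinity. The path $\tau\mapsto[L^\tau]$ is continuous, and its closure contains a point which underlies a polarized complex variation of Hodge structure.

By Tannaka duality, a dense quasi-unipotent $\rho$ thus gives dense representations $\rho^\tau$ with $W_{\rho^\tau}\simeq(W_\rho)^\tau$. By (2.5.2), $\rho\in\Sigma^\circ$ implies $\rho^\tau\in\Sigma^\circ$.

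**Proposition 2.8.** *The set $\Sigma^\circ$ consists of finitely many conjugacy classes, all Hodge.*

**Proof:** The closure $\bar\Sigma^\circ$ is a union of components of $\Sigma$. Let $C$ be a connected component of the variety $\pi(\bar\Sigma^\circ)$. By 2.6 it contains $\pi(\rho)$ for some quasi-unipotent $\rho\in\Sigma^\circ$. By 2.7 it contains a Hodge point $x$.

Suppose $C\ne\{x\}$. Then $x\in\pi(T)$ for a component $T$ of $\bar\Sigma^\circ$ with $\dim\pi(T)>0$. The fiber of $T$ above $x$ contains a closed orbit. A point $\rho_0$ of that orbit is semisimple, hence Hodge.

The good points of $T$ form the complement of countably many proper closed subsets. So there is a good $\rho^*\in T$ with $\pi(\rho^*)\neq x$. Join $\rho_0$ to $\rho^*$ by an irreducible curve in $T$, normalize it, and complete it at a point above $\rho_0$. This gives $\rho:\Gamma\to G(\mathbb C[[t]])$ with non constant traces. It is good, since the generic point of the curve specializes to $\rho^*$. This contradicts 2.4 (i).

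So $\pi(\Sigma^\circ)$ is a finite set of Hodge points. A fiber of $\pi$ contains only finitely many dense conjugacy classes.

**Proposition 2.9.** *For $\rho\in\Sigma^\circ$, the traces of each factor are algebraic integers.*

**Proof:** We follow Esnault and Groechenig [14] and Klevdal and Patrikis [22], with $\Sigma^\circ$ in place of their set of cohomologically rigid local systems.

By 2.8, the classes in $\Sigma^\circ$ have representatives over $\bar{\mathbb Q}$. Choose a finite place $\lambda$ of $\bar{\mathbb Q}$ at which these are all integral. Let $\lambda'$ be any finite place.

Spread out $X$, the curves $Z_a$ and normal crossing compactifications of them. Specialize to a finite field $\mathbb F$ whose characteristic $p$ is prime to $\lambda$, to $\lambda'$, and to the pro-orders of the finitely many $\lambda$-adic images. The specialization map $\hat\Gamma\to\pi_1^{\rm tame}(X_{\bar{\mathbb F}})$ is onto, and is an isomorphism on prime to $p$ quotients. It is compatible with the corresponding maps for the $Z_a$.

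For $\mu=\lambda,\lambda'$, let $S_\mu$ be the set of classes of continuous representations $\pi_1^{\rm tame}(X_{\bar{\mathbb F}})\to G(\bar{\mathbb Q}_\mu)$ whose pull back to $\Gamma$ is in $\Sigma^\circ$. It injects into $\Sigma^\circ/G$, and $S_\lambda=\Sigma^\circ/G$.

By (2.5.2), Frobenius permutes $S_\lambda$. After enlarging $\mathbb F$, it acts trivially. A dense subgroup of $G$ has trivial centralizer, so each $\rho\in S_\lambda$ extends uniquely to $\pi_1(X_{\mathbb F})$. The extension is continuous, the normalizer of a compact Zariski dense subgroup being compact.

Drinfeld's theorem [13, 1.4.1] gives a bijection $\rho\mapsto\rho'$ from the classes of dense $\lambda$-adic representations of $\pi_1(X_{\mathbb F})$ in $G$ to the dense $\lambda'$-adic ones. For every $W$, the sheaves $W_\rho$ and $W_{\rho'}$ have the same Frobenius characteristic polynomials.

Since $G$ is connected and semisimple, $\rho'$ is still dense on the geometric fundamental group. It is tame, as companions of tame sheaves are [14]. The sheaves $W_\rho$ and $W_{\rho'}$ are pure of weight $0$ [24], so are geometrically semisimple on $Z_a$. The dimension of their geometric invariants on $Z_a$ is then the number of poles of absolute value $|\mathbb F|^{-1}$ of their common $L$-function. By (2.5.2), $\rho'$ defines a member of $S_{\lambda'}$.

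By uniqueness of the extensions, the resulting map $S_\lambda\to S_{\lambda'}$ is injective. So $S_{\lambda'}=\Sigma^\circ/G$, and all traces are integral at $\lambda'$.

**2.10. Proof of 2.4 ⇒ 1.5:** Let $\rho$ be good for some $Z\not\subset X_1$. Let $L$ be one of its factors, and $k$ the trace field of $L$. The Galois conjugates of $\rho$ are good for the same $Z$, hence Hodge by 2.8. The traces are integers by 2.9. It follows that $L$ is a direct factor of a polarized integral variation, by the proof of [28, Theorem 5].

We now bound $[k:\mathbb Q]$ by the height gap theorem, in the way it is used for lattices in [18]. Fix a finite symmetric generating set $A$ of $\Gamma$, and define $L$ over a number field $k'$. For a place $v$ of $k'$, let $R_v$ be the joint spectral radius of the image of $A$. Since the monodromy is not virtually solvable, Breuillard's theorem [11] gives
$$\frac1{[k':\mathbb Q]}\sum_v[k'_v:\mathbb Q_v]\,\log^+R_v\ \ge\ \varepsilon(r)>0 .$$

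We have $R_v=1$ at the finite places and at the unitary ones. At the remaining places, $R_v\le c_0$, for a constant $c_0$ depending only on $X$, $A$ and $r$. This is the distance decreasing property of period maps, as in [12, §1].

The $[k:\mathbb Q]$ conjugates of $L$ are pairwise non isomorphic. By 2.4 (ii), at most $mn$ of them are not unitary. Hence
$$[k:\mathbb Q]\ \le\ mn\,\log c_0/\varepsilon(r).$$

The trace of a given $\gamma\in\Gamma$ on $L$ is therefore an algebraic integer of bounded degree with bounded conjugates. It takes finitely many values as $Z$ and $\rho$ vary. Finitely many traces determine $L$, and the factors determine $\rho$ up to finitely many classes. This proves 1.5.

**2.11. Heuristics for 2.4.** A flat section over $Z$ of a variation of mixed Hodge structure keeps its position in the Hodge filtration. This imposes equations on $Z$. Proposition 4.2 says that a Zariski dense set of curves can satisfy at most $n$ independent equations of this kind, even if the variation changes from curve to curve, provided its rank stays bounded.

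In (ii), each non unitary factor contributes an equation. In (i), the equations come from the successive infinitesimal neighborhoods of $\rho_0$. The difficulty there is that the arc $\rho$ may remain degenerate to an arbitrarily high order in $t$, so that no bounded truncation of it is of any use. We replace the order in $t$ by the weight, for which the gaps can be bounded.

## 3. Preliminaries.

**3.1.** Let $Y$ be a smooth connected quasi-projective variety. A *variation* on $Y$ will be a real, graded polarizable, admissible variation of mixed Hodge structure, with quasi-unipotent monodromy at infinity. We use the following facts.

**(a)** The flat sections of a variation form a mixed Hodge substructure of each fiber, and its filtrations do not depend on the fiber [29, 4.19].

**(b)** The local system of a pure variation is semisimple, and its factors of rank one are unitary [12].

**(c)** The complexification of a mixed Hodge structure has a grading which splits $W$, is functorial, and is compatible with tensor products. It comes from Deligne's bigrading.

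**(d)** A real element of $W_{-1}\cap F^0$ is zero.

For a variation $\mathcal E$ and a point $z$, let $\mathfrak m(\mathcal E)\subset\mathrm{End}(\mathcal E_z\otimes\mathbb C)$ be the Lie algebra of the Zariski closure of the monodromy. It is defined over $\mathbb R$. The following lemma is André's [2], with real coefficients.

**Lemma 3.2.** *The algebra $\mathfrak m(\mathcal E)$ is a mixed Hodge substructure of $W_0\mathrm{End}(\mathcal E_z)$. The Lie algebra of the unipotent radical is $\mathfrak n(\mathcal E)=W_{-1}\mathfrak m(\mathcal E)$.*

**Proof:** The real monodromy group is the stabilizer of a real line in a tensor space $T$. By (b), it acts on this line through $\pm1$. So $\mathfrak m(\mathcal E)$ is the annihilator of $H^0(Y,T\otimes T)$, and (a) applies. The second assertion follows from the semisimplicity of $\mathrm{Gr}^W\mathcal E$.

By (c), $\mathfrak m(\mathcal E)=\bigoplus_{j\ge0}\mathfrak m_j(\mathcal E)$, where $\mathfrak m_j$ lowers weights by exactly $j$.

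**3.3.** Let $\mathcal V$ be a pure variation of weight $0$. Let $\mathcal C_N$ be the class of complex local systems with a filtration in $N$ steps whose graded pieces are direct factors of sums of copies of $\mathcal V_{\mathbb C}$. The next lemma is a form of the results of Hain [19] and of Eyssidieux and Simpson [17].

**Lemma 3.4.** *There are variations $\mathcal V=\mathcal E_1\subset\mathcal E_2\subset\cdots$ with the following properties.*

*(i) The complexification of $\mathcal E_N$ is in $\mathcal C_N$, and every member of $\mathcal C_N$ embeds in a sum of copies of it.*

*(ii) The rank of $\mathcal E_N$ is bounded in terms of $N$, the rank of $\mathcal V$ and the number of generators of $\pi_1(Y)$.*

*(iii) The weights of $\mathcal E_2$ are among $0,1,2$.*

**Proof:** For a variation $\mathcal H$, every morphism of mixed Hodge structures $\mathbb R\to H^1(Y,\mathcal H)$ is the class of an extension of variations of $\mathbb R$ by $\mathcal H$. This follows from Saito's theory [27]: variations are the smooth mixed Hodge modules, and $\mathrm{Ext}^2$ vanishes for mixed Hodge structures.

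Put $H=H^1(Y,\mathcal Hom(\mathcal V,\mathcal E_N))$. The identity of $H$ is then the class of an extension of variations
$$0\to\mathcal E_N\to\mathcal U\to H\otimes\mathcal V\to0 .$$
Set $\mathcal E_{N+1}=\mathcal U\oplus\mathcal V$.

Let $0\to L'\to L\to L''\to0$, with $L'\in\mathcal C_N$ and $L''\in\mathcal C_1$. Every extension of $L''$ by $\mathcal E_{N,\mathbb C}$ is a pull back of $\mathcal U_{\mathbb C}$. Hence every map $L'\to\mathcal E_{N,\mathbb C}$ extends to a map $L\to\mathcal U_{\mathbb C}$. Together with the maps $L''\to\mathcal V_{\mathbb C}$, this gives (i) by induction.

Assertion (ii) is clear. For (iii), $H^1$ of a pure variation of weight $0$ has weights $1$ and $2$, as one sees by restricting to a general curve section.

**Lemma 3.5.** *For $N\ge2$ and $j\ge3$, one has $\mathfrak m_j(\mathcal E_N)\subset[\mathfrak n(\mathcal E_N),\mathfrak n(\mathcal E_N)]$. Thus $\mathfrak n(\mathcal E_N)$ is generated by $\mathfrak m_1+\mathfrak m_2$.*

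**Proof:** Write $\mathfrak n=\mathfrak n(\mathcal E_N)$, and let $R$ be a Levi subgroup of the monodromy group. Every simple $R$-submodule of $\mathfrak n$ occurs in $\mathrm{End}(\mathcal V_z\otimes\mathbb C)$. So for $u\in\mathfrak n-[\mathfrak n,\mathfrak n]$ there is an $R$-map
$$\alpha:\mathfrak n/[\mathfrak n,\mathfrak n]\to\mathrm{End}(\mathcal V_z\otimes\mathbb C),\qquad\alpha(u)\ne0 .$$
It defines a representation of the monodromy group which is an extension of $\mathcal V_{\mathbb C}$ by itself, and on which $u$ acts non trivially. By 3.4 (i), $u$ acts non trivially on $\mathcal E_2$. By 3.4 (iii), $\mathfrak m_j$ acts trivially on $\mathcal E_2$ for $j\ge3$.

**Lemma 3.6.** *Let $\mathcal Y\to B$ be the complement of a relative normal crossing divisor $D$ in a smooth projective family. Consider all variations of rank at most $N$ on its fibers. Their algebraic flat bundles $(E,\nabla)$, with the subbundles of the Hodge filtration, form a bounded family.*

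**Proof:** Fix a relative polarization. Let $\bar E$ be the canonical extension whose residues have eigenvalues in $[0,1)$. Its Chern classes are expressed by the residues [16, Appendix B]. They are therefore bounded, and there are finitely many Hilbert polynomials.

A saturated subsheaf stable under $\nabla$ has degree $\le0$, by the residue formula. A step of the Harder–Narasimhan filtration is stable under $\nabla$ as soon as the gap in slopes after it exceeds a constant depending on $\Omega^1(\log D)$. Hence the maximal slope of $\bar E$ is bounded above. So the $\bar E$ form a bounded family [21, 3.3.7], and so do the logarithmic connections on them.

On a general curve section, $F^p\mathrm{Gr}^W$ has parabolic degree $\ge0$, by Griffiths' positivity. By admissibility, so does $F^p$. Thus the saturation of $F^p$ in $\bar E$ has degree at least $-N\deg D$. Grothendieck's lemma [21, 1.7.9] bounds these subsheaves.

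## 4. Proof of 2.4

**4.1.** We must show that the curves for which (i) fails, and those for which (ii) fails, do not have Zariski dense union. We argue by contradiction, starting from a dense set $\mathcal Z$ of such curves. We are free to pass to a dense subset, and to replace each curve by an open part of it.

Fix a projective embedding of $X$. Let $d\ge1$ be the least integer with the following property: a dense subset of $\mathcal Z$ consists of curves each contained in an irreducible subvariety of dimension $d$, and these subvarieties have bounded degree.

They form finitely many algebraic families. Stratify the bases, resolve singularities in families, and pass to a dense subset of $\mathcal Z$. We obtain one family $\mathcal Y\to B$ as in 3.6, with $B$ smooth and connected, whose fibers are smooth connected locally closed subvarieties of $X$ of dimension $d$. Each $Z\in\mathcal Z$ lies in the closure of a fiber $Y_Z$.

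The boundaries of the fibers have bounded degree and dimension $<d$. By minimality, the curves contained in them are not dense. We may therefore assume $Z\subset Y_Z$. The family dominates $X$, so each $Y_Z$ is mobile.

**Proposition 4.2.** *For each $Z\in\mathcal Z$, let $\mathcal E_Z$ be a variation on $Y_Z$, of rank bounded independently of $Z$. Then there are $Z\in\mathcal Z$ and $z\in Z$ with the following property. Put $\mathcal E=\mathcal E_Z$, $I=H^0(Z,\mathcal E)$ and $\mathfrak m=\mathfrak m(\mathcal E)$, the monodromy being taken on $Y_Z$. Then the image of $[\mathfrak m,\mathfrak m]$ in*
$$\mathrm{Hom}(I,\mathcal E_z)_{\mathbb C}/F^0$$
*has dimension at most $n$.*

The proof uses the method by which Blázquez-Sanz, Casale, Freitag and Nagloo [9] prove the Ax–Schanuel theorem. Its application to atypical intersections goes back to [8].

**Proof:** We may assume that the rank $N$ of $\mathcal E_Z$ and the dimension $s$ of $I$ are constant. Choose a basis $v_1,\dots,v_s$ of $I_{\mathbb C}$ adapted to the Hodge filtration, with $v_a$ exactly in $F^{p_a}$. By 3.1 (a), $v_a$ is a section of the subbundle $F_a=F^{p_a}$ along all of $Z$.

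By 3.6, there are a scheme $B'\to B$ of finite type and a relative flat bundle $(E,\nabla)$ on $\mathcal Y\times_BB'$, with subbundles $F_1,\dots,F_s$, such that the data attached to each $Z$ occur above a point of $B'$.

Let $P$ be the bundle of frames $p:\mathbb C^N\to E_y$. Let $\Omega=p^{-1}\nabla p$ be the connection form, relative to $B'$. It satisfies $d\Omega+\Omega\wedge\Omega=0$. Define the closed subvariety $Q\subset P$ by the conditions $p(e_a)\in F_a$ for $a\le s$. A *lift* of $Z$ is a horizontal frame over a disk in $Z$ such that $p(e_a)=v_a$ for $a\le s$. Lifts are analytic curves in $Q$ on which $\Omega$ vanishes.

Consider pairs $(Q',f)$ such that:

- $Q'\subset Q$ is irreducible, locally closed, and dominates $X$;
- $f$ is a morphism from $Q'$ to a variety, through which the map to $B'$ factors;
- the lifts contained in fibers of $f$ have Zariski dense union in $Q'$.

Such pairs exist: take an open part of a suitable component of the Zariski closure of the union of all lifts. The conditions persist when $Q'$ is shrunk. Choose a pair whose general fiber has least dimension. Shrink it so that $f$ is smooth and $\Omega$ has constant rank on $\ker df$. We then have a morphism
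$$g:Q'\to\mathrm{Grass}(\mathfrak{gl}_N),\qquad g(p)=\Omega(\ker df_p).$$

Let $\xi$ be a local vector field tangent to the fibers of $f$, with $\Omega(\xi)=0$. On the fibers,
$$\mathcal L_\xi\Omega=d\,\iota_\xi\Omega-\iota_\xi(\Omega\wedge\Omega)=0 .$$
So $g$ is constant along the flow of $\xi$. In particular it is constant on each lift contained in a fiber. Thus $(Q',(f,g))$ is again a pair as above. By minimality, $g$ is locally constant on the fibers of $f$.

The curves having a lift in a fiber of $f$ are dense in $X$. For such a $Z$, let $\Phi$ be the connected component of the fiber containing the lift. The closure of the image of $\Phi$ in $X$ contains $Z$, lies in $\bar Y_Z$, and has bounded degree. By the minimality of $d$, we can choose $Z$ so that $\Phi\to Y_Z$ is dominant. Take a point $p$ of the lift, above $z\in Z$, and use it to identify $E_z$ with $\mathbb C^N$.

Let $\mathfrak s$ be the constant value of $g$ on $\Phi$. Since $d\Omega$ is also $\mathfrak s$-valued on $\Phi$, the structure equation shows that $\mathfrak s$ is a Lie algebra. In the tautological frame, the pull back of $\nabla$ to $\Phi$ has its connection matrix in $\mathfrak s$. Its monodromy thus lies in the connected Lie group with Lie algebra $\mathfrak s$.

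The image of $\pi_1(\Phi)$ has finite index in $\pi_1(Y_Z)$, so $\mathfrak m$ is contained in the algebraic hull of $\mathfrak s$. A Lie algebra and its algebraic hull have the same derived algebra [10, 7.9]. Therefore
$$[\mathfrak m,\mathfrak m]\subset\mathfrak s=\Omega(T_p\Phi).$$

The vectors of $T_p\Phi$ with zero image in $T_zY_Z$ form a subspace of codimension at most $n$. They are tangent to $Q$, so their images under $\Omega$ send each $v_a$ into $F_a$. These images therefore lie in $F^0\mathrm{Hom}(I,\mathcal E_z)$. This proves 4.2.

**4.3. Proof of 2.4 (ii):** Suppose that (ii) fails for every $Z\in\mathcal Z$. For each $Z$ we can choose good Hodge representations $\rho^0,\dots,\rho^n$ such that $\rho^a$ has a non unitary factor $L_a$ which is not a factor of any $\rho^b$ with $b<a$. Apply 4.2 to the restriction to $Y_Z$ of
$$\mathcal E=\mathcal V(\rho^0)\oplus\dots\oplus\mathcal V(\rho^n).$$

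Each factor is self dual and polarized, hence isomorphic to its complex conjugate. Take one simple group for each isomorphism class of factors. By the lemma of Goursat and Ribet, $\Gamma$ is dense in their product, and by 2.2 so is $\Gamma_{Y_Z}$. Thus $\mathfrak m=[\mathfrak m,\mathfrak m]$ is the sum of the corresponding simple Lie algebras. Each of them is a real Hodge substructure of weight $0$.

Let $\mathfrak m^a$ be the simple algebra corresponding to $L_a$. Since $L_a$ is not unitary, $\mathfrak m^a$ is not purely of type $(0,0)$. Its components of type $(p,-p)$ with $p\ne0$ generate an ideal, hence all of it.

The space $I^a=H^0(Z,\mathcal V(\rho^a))$ is a real Hodge structure. Its complexification contains a non zero vector of $V$, which $\mathfrak m^a$ does not kill. So the annihilator of $I^a$ in $\mathfrak m^a$ is a proper real subalgebra. Hence some $u_a\in\mathfrak m^a$ of type $(p,-p)$, with $p<0$, does not kill $I^a$.

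This $u_a$ has non zero image in $\mathrm{Hom}(I^a,\mathcal V(\rho^a)_z)_{\mathbb C}/F^0$, and it acts by zero on $\mathcal V(\rho^b)$ for $b<a$. The images of $u_0,\dots,u_n$ in $\mathrm{Hom}(I,\mathcal E_z)_{\mathbb C}/F^0$ are therefore independent. This contradicts 4.2.

**4.4.** Suppose now that (i) fails for every $Z\in\mathcal Z$, and choose for each $Z$ an arc $\rho$ with non constant traces. Form on $Y_Z$ the variations $\mathcal E_N$ of 3.4, starting from $\mathcal V=\mathcal V(\rho_0)$. Put
$$c=3+(2n+1)(2r+2).$$
By 3.4 (ii), the rank of $\mathcal E_c$ is bounded independently of $Z$. Apply 4.2 to these variations, and fix the resulting $Z$ and $z$. Write $Y=Y_Z$ and $I_N=H^0(Z,\mathcal E_N)$.

The image of $[\mathfrak n(\mathcal E_c),\mathfrak n(\mathcal E_c)]$ in $\mathrm{Hom}(I_c,\mathcal E_{c,z})_{\mathbb C}$ is defined over $\mathbb R$ and lies in $W_{-1}$. By 3.1 (d), its real points inject modulo $F^0$, into a space of complex dimension at most $n$. Hence:

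**(4.4.1)** *The image of $[\mathfrak n(\mathcal E_c),\mathfrak n(\mathcal E_c)]$ in $\mathrm{Hom}(I_c,\mathcal E_{c,z})_{\mathbb C}$ has dimension at most $2n$.*

Put $K=\mathbb C((t))$. Let $v\in V[[t]]$ be a non zero vector fixed by $\rho(\pi_1(Z,z))$. The local system $L_N=V_\rho/t^N$ on $Y$ belongs to $\mathcal C_N$, so it embeds in a sum of copies of $\mathcal E_{N,\mathbb C}$. Thus $\mathfrak m(\mathcal E_N)$ maps onto the monodromy Lie algebra of $L_N$, which is a subalgebra of $\mathfrak g[t]/t^N$.

The restriction maps $\mathfrak m(\mathcal E_{N+1})\to\mathfrak m(\mathcal E_N)$ are onto and respect the gradings. Put $\mathfrak p_j=\varprojlim\mathfrak m_j(\mathcal E_N)$ and $\mathfrak n=\varprojlim\mathfrak n(\mathcal E_N)$. In the limit we obtain a homomorphism
$$\varphi:\mathfrak n\to\mathfrak g[[t]],$$
equivariant under $\pi_1(Y,z)$. Let $\mathfrak a\subset\mathfrak g_K$ be the $K$-span of its image.

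**Lemma 4.5.** *The subspace $\mathfrak a$ is a non zero ideal of $\mathfrak g_K$.*

**Proof:** It is stable under $\rho(\Gamma_Y)$, which is dense by 2.2. So it is an ideal.

Suppose $\mathfrak a=0$. Then the monodromy group of each $L_N$ is reductive, hence conjugate in $G(\mathbb C[t]/t^N)$ into the Levi subgroup $G(\mathbb C)$. So the traces of $\mathrm{Ad}\,\rho$ are constant on $\Gamma_Y$.

Let $A$ be the $\mathbb C$-span of $\mathrm{Ad}\,\rho(\Gamma_Y)$. By Burnside's theorem it spans $\bigoplus\mathrm{End}(\mathfrak g_{i,K})$ over $K$. The trace form is non degenerate and has values in $\mathbb C$ on $A$, so $A$ has finite dimension over $\mathbb C$.

An element $\gamma$ normalizing $\Gamma_Y$ preserves $A$ by conjugation. The ratios of the eigenvalues of each $\mathrm{Ad}\,\rho_i(\gamma)$ are therefore in $\mathbb C$. One of the eigenvalues is $1$, so all are in $\mathbb C$. By 2.2, every element of $\Gamma$ has a power normalizing $\Gamma_Y$. So all traces of $\mathrm{Ad}\,\rho$ are constant, contrary to the choice of $\rho$.

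**Lemma 4.6.** *For every $a\ge1$, there are $j$ with $a\le j\le a+2r+1$ and $u\in\mathfrak p_j$ such that $\varphi(u)v\ne0$.*

**Proof:** Let $\mathfrak a_j$ be the $K$-span of the images of the Lie words of degree $j$ in elements of $\mathfrak p_1$ and $\mathfrak p_2$. By 3.5, every element of $\varphi(\mathfrak n)$ is a $t$-adic limit of combinations of such images. A $K$-subspace of $\mathfrak g_K$ is closed, so $\mathfrak a=\sum\mathfrak a_j$.

For $j\ge3$ we have $\mathfrak a_j=[\mathfrak a_1,\mathfrak a_{j-1}]+[\mathfrak a_2,\mathfrak a_{j-2}]$. If two consecutive $\mathfrak a_j$ vanished, all later ones would, and $\mathfrak a$ would be nilpotent. This is excluded by 4.5. So the spaces
$$S_e=\mathfrak a_a+\mathfrak a_{a+1}+\dots+\mathfrak a_{a+1+2e}\qquad(e\ge0)$$
are non zero. They increase, and $[\mathfrak a_1+\mathfrak a_2,S_e]\subset S_{e+1}$.

For some $e\le r$ we have $S_e=S_{e+1}$. Then $S_e$ is a non zero ideal of $\mathfrak a$, so it contains one of the $\mathfrak g_{i,K}$. Since $V^{G_i}=0$, it does not kill $v$.

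**Lemma 4.7.** *Let $j<c$, and let $u\in\mathfrak p_j$ satisfy $\varphi(u)v\neq0$. Then $u$ does not kill $I_c$.*

**Proof:** For $N$ large, $\varphi(u)v$ is non zero in $L_N$. Embedding $L_N$ in a sum of copies of $\mathcal E_{N,\mathbb C}$, we see that $u$ does not kill $I_N$.

By 3.1 (a) and (c), $I_{N,\mathbb C}$ is a graded subspace of the fiber. So it contains a homogeneous $w$, of weight $b$ say, with $uw\neq0$. The vector $uw$ is homogeneous of weight $b-j$. It therefore remains non zero in the local system
$$W_b\,\mathcal E_{N,\mathbb C}\,/\,W_{b-j-1}\,\mathcal E_{N,\mathbb C}.$$

By 3.1 (b), this local system belongs to $\mathcal C_{j+1}\subset\mathcal C_c$. By 3.4 (i), it embeds in a sum of copies of $\mathcal E_{c,\mathbb C}$. The components of the image of $w$ are flat sections over $Z$, and $u$ does not kill all of them.

**4.8. End of the proof of 2.4 (i):** Apply 4.6 with $a=3+e(2r+2)$, for $e=0,\dots,2n$. We get integers $3\le j_0<\dots<j_{2n}<c$ and elements $u_e\in\mathfrak p_{j_e}$ with $\varphi(u_e)v\ne0$.

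By 3.5, the images of the $u_e$ in $\mathfrak m(\mathcal E_c)$ lie in $[\mathfrak n(\mathcal E_c),\mathfrak n(\mathcal E_c)]$. By 4.7, their images in $\mathrm{Hom}(I_c,\mathcal E_{c,z})_{\mathbb C}$ are non zero. These $2n+1$ images are homogeneous of distinct weights, hence independent. This contradicts (4.4.1), and proves 2.4.
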